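# The homotopy hypothesis for Grothendieck and Batanin ∞-groupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every coherator, Grothendieck ∞-groupoids form a proper Quillen model category that is Quillen equivalent to topological spaces. We deduce that Lanari's globular path object carries the full structure of an ∞-groupoid, and that Grothendieck $n$-groupoids model homotopy $n$-types for every $n$. The same method shows that Batanin–Leinster weak $\omega$-groupoids model homotopy types, and settles Lanari's conjecture on adjoining inverses to a coherator for ∞-categories.

## 1. Introduction

Grothendieck [G] defined weak ∞-groupoids as the models of a *coherator* and conjectured that they model homotopy types (see [M, A2]). Batanin [Ba] made the same conjecture for his weak $\omega$-groupoids. To my knowledge, the best previous results are the following.

* Lanari [L1] constructed a globular set $\mathbb PX$ of cylinders in an ∞-groupoid $X$. He equipped it with compositions, identities and inverses (Theorem 6.5 there), and with the categorical operations of dimension at most 2. Taylor [T3] gave a second construction of these cylinders.
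* Henry [H] reduced Grothendieck's conjecture to the *pushout conjecture*: for cofibrant $X$, the map $X\to X\amalg_{D_n}D_{n+1}$ is a weak equivalence. This would give a semi-model structure. Both conjectures are treated as open in [T1, T2].
* Lanari [L2] and Henry–Lanari [HL] obtained the semi-model structure and the homotopy hypothesis for 3-groupoids.
* Cisinski [C], building on Berger [Be], proved that Batanin's fundamental $\omega$-groupoid functor is faithful and conservative on homotopy categories.

We prove four theorems. The terms are defined in §2.

**Theorem A.** *Let $T$ be any coherator. Then $\mathrm{Mod}(T)$ has a proper combinatorial Quillen model structure with the usual weak equivalences, whose generating cofibrations and trivial cofibrations are*
$$I=\{F\partial D_n\to FD_n\}_{n\ge0},\qquad J=\{F\sigma\colon FD_n\to FD_{n+1}\}_{n\ge 0}.$$
*The adjunction $|-|\colon \mathrm{Mod}(T)\rightleftarrows \mathrm{Top}:\Pi$ is a Quillen equivalence.*

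Thus the homotopy hypothesis holds, and the pushout conjecture holds for all $X$, cofibrant or not. The theorem covers Grothendieck's original coherators as well as the *graded* ones used in [A2, H, L1].

**Theorem B.** *For a graded coherator $T$, Lanari's functor $\mathrm{Cyl}\colon\Theta_0\to\mathrm{Mod}(T)$ extends to $T$ so that its two end inclusions are natural. Hence $\mathbb PX$ is an ∞-groupoid, functorially in $X$, and $\mathbb PX\to X\times X$ is a morphism of ∞-groupoids.*

**Theorem C.** *For a graded coherator and any $n\geq 0$, the $n$-groupoids carry a Quillen model structure transferred from that of Theorem A. Their homotopy theory is equivalent to that of homotopy $n$-types.*

**Theorem D.** *Let $T$ be a categorical coherator, for example the theory of Batanin–Leinster weak $\omega$-categories.*

1. *$\Pi$ is an equivalence of homotopy theories from spaces to groupoidal $T$-models.*
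2. *Freely adjoining left and right inverses to $T$ gives a coherator for ∞-groupoids. Freely adjoining two-sided inverses does not.*

Part 2 settles [L1, Conjecture 8.1] for freely adjoined inverses. The conjecture is false with the two-sided inverses of [L1, Definition 6.4], and true once left and right inverses are kept separate.

**Method.** We study the homotopy colimit $RX$ of a model $X\colon T^{op}\to\mathrm{Set}$, a realization considered for Batanin's theory in [Be, C]. In §3 we show that $R$ turns cell attachments into cell attachments up to homotopy. This uses only that $T$ is free, through a construction of Nikolaus [N] and Bourke [Bo]. In §4 we show that $RX$ has the same homotopy groups as $X$. To do so we factor $T\to *$ through a tower of quotient categories. Left Kan extension along each step turns out to be a delooping in the sense of Segal [S]. The theorems follow in §§5–6.

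## 2. Conventions

### Globular sets

Let $\mathbb G$ be the globe category and $D_n$ the representable globular set. Write $K^{<n}$ for the cells of $K$ of dimension less than $n$, and put $\partial D_n=D_n^{<n}$. The geometric realization $\|K\|$ is a CW complex with one cell for each cell of $K$, and $\|D_n\|$ is the ball $\mathbb B^n$. The *globular sums* form a full subcategory $\Theta_0$ of globular sets. They are indexed by finite planar trees and have contractible realizations.

An *$n$-boundary* in $X$ is a map $s\colon\partial D_n\to X$, where $n\ge0$. Its extensions to $D_n$ form the set $\mathrm{Fill}(s)$ of *fillers*. Write $x\le y$ if there is a cell $x\to y$. Let $\pi(X,s)$ be the quotient of $\mathrm{Fill}(s)$ by the equivalence relation generated by $\le$.

Call $X$ *contractible* if every boundary has a filler. A *trivial fibration* is a map with the right lifting property against all $\partial D_n\to D_n$. It induces bijections on all the sets $\pi(X,s)$.

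### Theories

A *globular theory* is an identity-on-objects functor $\Theta_0\to T$ preserving globular sums. A *model* is a presheaf $X$ on $T$ such that $X(A)$ is canonically the set of globular maps $A\to X$. The category $\mathrm{Mod}(T)$ is locally finitely presentable, and its filtered colimits are computed in presheaves. Write $FK$ for the free model on a globular set $K$. For a globular sum $A$, the model $FA$ is the presheaf represented by $A$.

A theory is *cellular* if it is the colimit $T=T_\omega$ of a sequence $\Theta_0=T_0\to T_1\to\cdots$ of the following kind. The theory $T_{\alpha+1}$ is obtained by freely adjoining a set of *generators* $\rho\colon D_{k_\rho}\to A_\rho$, with $k_\rho\ge1$ and with prescribed boundaries $\partial\rho\colon\partial D_{k_\rho}\to F_\alpha A_\rho$.

Thus a $T_{\alpha+1}$-model is a $T_\alpha$-model $X$ with a chosen filler $\rho(a)$ of $a\circ\partial\rho$, for every such $\rho$ and every $a\in X(A_\rho)$. Morphisms preserve the chosen fillers. A $T$-model is a globular set with compatible $T_\alpha$-structures [M, Bo]. We call $T$ *graded* if $\dim A_\rho\le k_\rho$ for every generator.

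A *coherator* is a cellular theory in which every $FA$ is contractible. This is the definition in [M]. The coherators of [A2, H, L1] are exactly the graded ones, by Corollary 3.2 below.

Let $\Theta$ be the theory of strict $\omega$-categories. A *categorical coherator* is a graded cellular theory with a morphism to $\Theta$ such that every $FA\to F_\Theta A$ is a trivial fibration. The theory of Leinster's initial operad with contraction [Le] is an example [A1, Bo].

The homogeneous coherators for ∞-categories of [A1], used in [L1], are also examples. Indeed, let $x,y$ be parallel $n$-cells of $FB$, and let $z$ be a strict cell between their images. Write $z=ih$ with $h\colon D_{n+1}\to A$ homogeneous and $i$ globular. Uniqueness of such factorizations gives $(x,y)=(ix',iy')$ for an admissible pair $(x',y')$. A filler of this pair maps to $h$, because parallel $(n+1)$-cells of $F_\Theta A$ are equal when $\dim A\le n+1$.

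**Lemma 2.1.** *Let $T$ be a coherator or a categorical coherator, $B$ a globular sum, and $s$ a boundary in $FB$. Then $(\mathrm{Fill}(s),\le)$ is a preorder which is empty or has a least element.*

*Proof.* For a coherator, $x\le y$ for all fillers $x,y$.

In $F_\Theta B$, every nonempty set of fillers is a product of finite linear orders. This follows by induction on the dimension of $s$. The objects of $F_\Theta B$ form a finite linear order, and each nonempty hom is a product of $\omega$-categories $F_\Theta B'$ with $B'$ a globular sum. Finally, a trivial fibration induces surjections on sets of fillers that preserve and reflect $\le$. ∎

By reflexivity and transitivity, both kinds of theory have identity operations $1_x$ and binary compositions $v\circ u$ in every dimension. Fix a choice of these.

A model is *groupoidal* if for every cell $u\colon x\to y$ there are a cell $v\colon y\to x$ and a cell between $v\circ u$ and $1_x$. This says that all cells are weakly invertible, since a category in which every arrow has a left inverse is a groupoid. Contractible models are groupoidal, and so are all models of a coherator.

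For groupoidal $X$, put $\pi_0X=\pi(X,\emptyset)$ and $\pi_n(X,x)=\pi(X,\partial 1^n_x)$, where $1^n_x$ is the $n$-fold identity of a 0-cell $x$. A *weak equivalence* is a morphism inducing bijections on all these sets.

Our *equivalences of homotopy theories* are pairs of functors that preserve weak equivalences and are mutually inverse up to zigzags of natural weak equivalences. They induce equivalences of simplicial localizations.

### Presentations

Let $\varphi\colon\|X\|\to W$ be a continuous map and $s$ an $n$-boundary in $X$. Let $\pi(W,\varphi s)$ be the set of extensions of $\varphi\|s\|$ to $\mathbb B^n$, up to homotopy rel boundary. Call $\varphi$ a *presentation* if
$$\pi(X,s)\to\pi(W,\varphi s)$$
is surjective for every $s$. These maps are then bijective. Indeed, if two fillers have the same image, the $(n+1)$-boundary they form is null-homotopic in $W$, so it has a filler.

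**Lemma 2.2.** *Let $f\colon X\to Y$ be a morphism of groupoidal models. Let $\|X\|\to V$ and $\|Y\|\to W$ be presentations, and let $g\colon V\to W$ make the square commute. The following are equivalent:*

1. *$f$ is a weak equivalence;*
2. *$g$ is a weak homotopy equivalence;*
3. *$\pi(X,s)\to\pi(Y,fs)$ is bijective for every $s$.*

*Moreover, $X$ is contractible if and only if $V$ is weakly contractible.*

*Proof.* The implications 2⇒3⇒1 are immediate. Every path component of $V$ contains the image of a 0-cell $x$. The filler $1^n_x$ identifies $\pi(V,\varphi\,\partial1^n_x)$ with $\pi_n(V,\varphi x)$, naturally in $V$. This gives 1⇒2.

If $X$ is contractible, every $\pi(X,s)$ is a point, so $V$ is weakly contractible. If $V$ is weakly contractible, every $\pi(X,s)$ is nonempty. ∎

## 3. Cell attachments

In this section $T$ is any cellular theory. Let $s_i\colon\partial D_{n_i}\to X$ be a family of boundaries in a model. *Attaching cells* $e_i$ along them means forming the pushout $X'$ of $X$ along $\coprod_i(F\partial D_{n_i}\to FD_{n_i})$. A model is *cellular* if it is the colimit of a sequence of such attachments starting from $\emptyset$.

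The next proof follows the construction in [N, Bo]. We need its details later.

**Lemma 3.1.** *Let $\alpha\le\omega$, and let $X'$ be obtained from $X$ by attaching cells $e_i$ in $\mathrm{Mod}(T_\alpha)$. Then the globular map $X\cup\{e_i\}\to X'$ is injective. If $T$ is graded and all $e_i$ have dimension at least $n$, then $X\to X'$ is bijective in dimensions less than $n$.*

*Proof.* The case $\alpha=0$ is clear. Assume the lemma for $\alpha$, and let $X$ be a $T_{\alpha+1}$-model. We define $T_\alpha$-models
$$X=Y_{-1}\subset Y_0\subset Y_1\subset\cdots. \tag{1}$$
The model $Y_0$ is obtained by attaching the $e_i$ in $\mathrm{Mod}(T_\alpha)$. For $m\ge 0$, the model $Y_{m+1}$ is obtained from $Y_m$, again in $\mathrm{Mod}(T_\alpha)$, by attaching a cell $e_{\rho,a}$ along $a\circ\partial\rho$ for each new generator $\rho$ and each $a\in Y_m(A_\rho)\setminus Y_{m-1}(A_\rho)$. All these maps are injective by induction.

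Make the union $Y_\infty$ a $T_{\alpha+1}$-model by keeping the given fillers on $X$ and setting $\rho(a)=e_{\rho,a}$ otherwise. Let $Z$ be a $T_{\alpha+1}$-model, and let $f\colon Y_0\to Z$ be a $T_\alpha$-morphism that preserves the chosen fillers of $X$. Then $f$ has a unique extension to a $T_{\alpha+1}$-morphism on $Y_\infty$, given recursively by $e_{\rho,a}\mapsto\rho(fa)$. Hence $Y_\infty=X'$, which proves injectivity.

In the graded case, suppose $Y_{m-1}\to Y_m$ is bijective below dimension $n$. Then each pair $(\rho,a)$ used to build $Y_{m+1}$ has $k_\rho\ge\dim A_\rho\ge n$. So $Y_m\to Y_{m+1}$ is also bijective below dimension $n$.

For $\alpha=\omega$, let $X'_\beta$ be the attachment computed in $\mathrm{Mod}(T_\beta)$. By (1), $X'_\beta\subset X'_{\beta+1}$. The union is a $T$-model with the universal property of $X'$, and both claims follow. ∎

**Corollary 3.2.** *Let $T$ be graded.*

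1. *$F(K^{<n})\to FK$ is bijective in dimensions less than $n$.*
2. *If every $k$-boundary in $FA$ has a filler whenever $\dim A\le k$, then $T$ is a coherator* (compare [L1, Proposition 3.8]).

*Proof.* Part 1 follows from the lemma. For part 2, cutting the tree of $A$ at height $k$ gives a globular sum $A'\subset A$ with $\dim A'\le k$ and $A'^{<k}=A^{<k}$. By part 1, every $k$-boundary in $FA$ comes from $FA'$. ∎

**Proposition 3.3.** *There is a functor $R$ from set-valued presheaves on $T$ to spaces, with a natural inclusion $\|X\|\subset RX$, having the following properties.*

1. *$R$ is obtained from $\|-\|$ by successively attaching cells of the form $X\mapsto X(A)\times\mathbb B^m$, along natural maps defined on $X(A)\times S^{m-1}$.*
2. *If $X'$ is obtained from a model $X$ by attaching cells $e_i$, then the inclusion $RX\cup\bigcup_i e_i\subset RX'$ is a trivial cofibration.*
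3. *The inclusion $\|X\|\subset RX$ represents the canonical map $\operatorname{hocolim}_{\mathbb G^{op}}X\to\operatorname{hocolim}_{T^{op}}X$.*

*Proof.* A functor satisfying property 1 preserves colimits of presheaves and sends subpresheaves to subcomplexes. So property 2 makes sense, by Lemma 3.1. We construct functors $R_\alpha$ with properties 1 and 2 for $T_\alpha$, starting from $R_0=\|-\|$.

*Construction of $R_{\alpha+1}$.* Apply property 2 to the cells of a globular sum $A$, one at a time. It shows that $\|A\|\to R_\alpha F_\alpha A$ is a weak equivalence, so $R_\alpha F_\alpha A$ is contractible. For each new generator $\rho$, choose a map
$$d_\rho\colon\mathbb B^{k_\rho}\to R_\alpha F_\alpha A_\rho$$
extending $\|\partial\rho\|$.

Let $X$ be a presheaf on $T_{\alpha+1}$ and let $a\in X(A_\rho)$. The two discs $\|\rho(a)\|$ and $R_\alpha(a)d_\rho$ in $R_\alpha X$ have the same boundary. Attach a $(k_\rho+1)$-cell $h_{\rho,a}$ along the sphere they form. Doing this for all $(\rho,a)$ defines $R_{\alpha+1}X$, and property 1 holds.

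*Property 2 for $R_{\alpha+1}$.* Use the filtration (1) of $X'$. The space $R_{\alpha+1}X'$ is the union of the subcomplexes
$$Q_m=R_\alpha Y_m\cup\{h_{\rho,a}: a\in Y_{m-1}(A_\rho)\},\qquad m\ge0.$$
The inclusion $R_{\alpha+1}X\cup\bigcup e_i\subset Q_0$ is a pushout of $R_\alpha X\cup\bigcup e_i\subset R_\alpha Y_0$, so it is a trivial cofibration. Next factor $Q_m\subset Q_{m+1}$ through
$$Q'_m=Q_m\cup\{e_{\rho,a},\,h_{\rho,a}: a\in Y_m(A_\rho)\setminus Y_{m-1}(A_\rho)\}.$$
One hemisphere of the boundary of $h_{\rho,a}$ is the new cell $e_{\rho,a}$. The other is $R_\alpha(a)d_\rho$, which lies in $R_\alpha Y_m\subset Q_m$. So $Q'_m$ is obtained from $Q_m$ by attaching balls along hemispheres, and $Q_m\subset Q'_m$ is a trivial cofibration. The inclusion $Q'_m\subset Q_{m+1}$ is a pushout of $R_\alpha Y_m\cup\bigcup e_{\rho,a}\subset R_\alpha Y_{m+1}$, which is a trivial cofibration by induction.

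*The limit.* Put $RX=\bigcup_\alpha R_\alpha X$. The inclusion in property 2 is the increasing union of the weak equivalences $R_\alpha X\cup\bigcup e_i\subset R_\alpha X'_\alpha$. By compactness it is a weak equivalence.

*Property 3.* By property 1, $RX$ is the coend $X\otimes_T R(F-)$. The diagram $R(F-)\colon T\to\mathrm{Top}$ is built from cells $T(A,-)\times\mathbb B^m$, so it is projectively cofibrant. It is objectwise contractible by property 2. The coend therefore computes the homotopy colimit. The same applies to $\|X\|=X\otimes_{\mathbb G}\mathbb B^\bullet$, and the inclusion is induced by the map of contractible weights $\mathbb B^\bullet\to R(FD_\bullet)$. ∎

## 4. The homotopy groups of $RX$

**Theorem 4.1.** *Let $T$ be a coherator or a categorical coherator, and let $X$ be a groupoidal model. Then $\|X\|\subset RX$ is a presentation.*

### Homotopical tools

In this section, limits and colimits of spaces are homotopy limits and colimits. For a small category $E$, let $\mathcal P(E)$ be the ∞-category of presheaves of spaces on $E$. A functor $q$ induces a restriction $q^*$ with left adjoint $q_!$. A transformation between colimit-preserving functors on $\mathcal P(E)$ is an equivalence if it is one on representables.

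We use three standard facts.

* **(H1)** Colimits of spaces commute with base change, and colimits of simplicial spaces commute with finite products [Lu, §§5.5.8, 6.1.3].
* **(H2)** If $S_\bullet$ is a Segal space whose homotopy category is a groupoid, then $S_1\simeq S_0\times_{\operatorname{colim}S}S_0$. Indeed, $S_\bullet$ is then a groupoid object, and groupoid objects in spaces are effective [Lu, §6.1.3].
* **(H3)** A map of simplicial spaces that is $(r-k)$-connected in each degree $k$ induces an $r$-connected map on colimits [ER, Lemma 2.4].

Here *$r$-connected* means bijective on $\pi_i$ for $i<r$ and surjective on $\pi_r$, at all base points. The condition is vacuous for $r<0$.

For a globular space $V\in\mathcal P(\mathbb G)$ and a globular set $K$, put $V\langle K\rangle=\mathrm{Map}(K,V)$. This sends pushouts of globular sets along monomorphisms to pullbacks. A map $f\colon V\to V'$ has *matching maps*
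$$m_k(f)\colon V(D_k)\to V\langle\partial D_k\rangle\times_{V'\langle\partial D_k\rangle}V'(D_k).$$
Call $f$ a *cover* if every $m_k(f)$ is surjective on $\pi_0$. Covers compose, because $m_k(gf)$ is $m_k(f)$ followed by a base change of $m_k(g)$.

A map from a globular set $X$ to the constant globular space on $W$ is the same as a map $\varphi\colon\|X\|\to W$. The target of its $k$-th matching map has set of components $\coprod_s\pi(W,\varphi s)$, where $s$ ranges over the $k$-boundaries of $X$. So it is a cover exactly when $\varphi$ is a presentation.

### A tower of quotients of $T$

Assume that $T$ is graded until the last step of the proof of Theorem 4.1.

By Corollary 3.2, a morphism $f\colon FA\to FB$ restricts uniquely to a morphism $f^{<n}\colon F(A^{<n})\to F(B^{<n})$. This is functorial in $f$. Let $E_n$ be the quotient of $T$ that identifies $f,g\colon A\to B$ when $f^{<n}=g^{<n}$. Thus
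$$E_n(A,B)=\{\text{globular maps }A^{<n}\to FB\text{ that extend to }A\}.$$
We obtain identity-on-objects functors
$$p_n\colon T\to E_n,\qquad q\colon E_{n+1}\to E_n.$$
Each $T(A,B)$ is nonempty, since we can send all cells of $A$ to the iterated identities of one 0-cell. So $E_0$ is equivalent to the terminal category.

Fix $n$, and let $\dim A\le n$. Form $A[k]$ from $A$ by replacing each $n$-cell $c$ with a chain
$$c_0\to c_1\to\cdots\to c_k$$
of $(n+1)$-cells between $n$-cells parallel to $c$. This is a globular sum: its tree has $k$ new leaves above each vertex of height $n$. If $\dim A<n$, then $A[k]=A$.

For a monotone map $\theta\colon[k]\to[l]$, there is a unique morphism $A[k]\to A[l]$ in $E_{n+1}$ that fixes $A^{<n}$ and sends $c_i$ to $c_{\theta(i)}$. It exists because $\le$ is a preorder. Thus $A[\bullet]$ is a cosimplicial object of $E_{n+1}$. In $E_n$, the inclusions $c\mapsto c_0$ give an isomorphism from the constant cosimplicial object $A$ to $A[\bullet]$.

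**Lemma 4.2.** *Let $Y\in\mathcal P(E_{n+1})$, let $Z=q_!Y$, and let $\dim A\le n$. The maps $Y(A[\bullet])\to Z(A[\bullet])\simeq Z(A)$ induce an equivalence*
$$\operatorname{colim}_{\Delta^{op}}Y(A[\bullet])\simeq Z(A).$$
*In particular $Y(A)\simeq Z(A)$ if $\dim A<n$, and $Y(A)\to Z(A)$ is surjective on $\pi_0$ if $\dim A=n$.*

*Proof.* Both sides preserve colimits in $Y$. So we may take $Y=E_{n+1}(-,B)$ and $Z=E_n(-,B)$.

A morphism $A[k]\to B$ in $E_{n+1}$ consists of a map $f\colon A^{<n}\to FB$ together with, for each $n$-cell $c$ of $A$, a chain $x_0\le\dots\le x_k$ in $\mathrm{Fill}(f\partial c)$. Hence
$$E_{n+1}(A[\bullet],B)=\coprod_{f\in E_n(A,B)}\ \prod_c \mathrm{Nerve}\big(\mathrm{Fill}(f\partial c)\big).$$
For $f\in E_n(A,B)$, each of these preorders is nonempty. By Lemma 2.1 it has a least element, so its nerve is contractible. ∎

A presheaf on $E_n$ restricts to $\Theta_0$ and to $\mathbb G$. Call $Y\in\mathcal P(E_n)$ *Segal* if the canonical map $Y(A)\to Y\langle A\rangle$ is an equivalence whenever $\dim A\le n$. If $Y\in\mathcal P(E_{n+1})$ is Segal, then $Y(D_n[\bullet])$ is a Segal space with objects $Y(D_n)$ and arrows $Y(D_{n+1})$.

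**Lemma 4.3.** *If $Y\in\mathcal P(E_{n+1})$ is Segal, then so is $Z=q_!Y$.*

*Proof.* By Lemma 4.2, $Y\langle K\rangle\simeq Z\langle K\rangle$ when $\dim K<n$, and $Z$ satisfies the Segal condition in dimensions less than $n$.

Let $\dim A=n$, and let $c$ range over the finitely many $n$-cells of $A$. Consider the following diagram of simplicial spaces, whose two lower rows are constant:
$$\begin{array}{ccc}
Y(A[\bullet])&\longrightarrow&\prod_cY(D_n[\bullet])\\
\downarrow&&\downarrow\\
Z(A)&\longrightarrow&\prod_cZ(D_n)\\
\downarrow&&\downarrow\\
Z\langle A^{<n}\rangle&\longrightarrow&\prod_cZ\langle\partial D_n\rangle .
\end{array}$$
In the bottom row we may replace $Z$ by $Y$. The globular set $A[k]$ is the pushout of $A^{<n}\leftarrow\coprod_c\partial D_n\to\coprod_cD_n[k]$. Since $Y$ is Segal, the outer rectangle is cartesian in each degree.

By (H1), it remains cartesian after taking colimits. By Lemma 4.2, the result is the lower square. That this square is cartesian says exactly that $Z(A)\simeq Z\langle A\rangle$. ∎

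**Lemma 4.4.** *Suppose also that the homotopy category of $Y(D_n[\bullet])$ is a groupoid. Then the unit $Y\to q^*Z$ is a cover of globular spaces.*

*Proof.* By Lemma 4.2, $m_k$ is an equivalence for $k<n$, and $m_n$ is the $\pi_0$-surjection $Y(D_n)\to Z(D_n)$.

Next, $\partial D_{n+1}=D_n\amalg_{\partial D_n}D_n$ and $Y\langle\partial D_n\rangle\simeq Z\langle\partial D_n\rangle$. So $m_{n+1}$ is the comparison map to the pullback in the square
$$\begin{array}{ccc}
Y(D_{n+1})&\longrightarrow&Z(D_{n+1})\\
\downarrow&&\downarrow\\
Y(D_n)^2&\longrightarrow&Z(D_n)^2 .
\end{array}$$
This square comes from the simplicial map $Y(D_n[\bullet])\to Z(D_n[\bullet])$. By Lemma 4.2, that map exhibits its target as the constant simplicial space on the colimit of its source. By (H2) the square is cartesian, so $m_{n+1}$ is an equivalence.

Finally, let $j\ge n+1$. In $E_{n+1}$, the maps $\sigma,\tau\colon D_j\to D_{j+1}$ are equal and invertible, the inverse being the identity operation. Hence, naturally in $V\in\mathcal P(E_{n+1})$, the map
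$$V(D_{j+1})\to V\langle\partial D_{j+1}\rangle=V(D_j)\times_{V\langle\partial D_j\rangle}V(D_j)$$
is the diagonal of $V(D_j)\to V\langle\partial D_j\rangle$. No choice of homotopy is involved. The map is corepresented by a map from a pushout to the *set-valued* presheaf $E_{n+1}(-,D_{j+1})$, and such a map is determined by its two components $\sigma$ and $\tau$.

Applying this to $Y$ and to $q^*Z$ shows that $m_{j+1}$ is the diagonal of $m_j$. By induction, $m_j$ is an equivalence for all $j\ge n+1$. ∎

### Proof of Theorem 4.1

**Step 1: descending the tower.** Fix $N\ge1$. Define a set-valued presheaf on $E_N$ by
$$Y^N(A)=\mathrm{Hom}\big(F(A^{<N}),X\big).$$
It is Segal, because $K\mapsto K^{<N}$ preserves colimits. The restriction map $X\to p_N^*Y^N$ is bijective on globular sums of dimension less than $N$. For $n<N$, put $Y^n=q_!Y^{n+1}\in\mathcal P(E_n)$. Every $Y^n$ is Segal, by Lemma 4.3.

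We check that the homotopy category of $S_\bullet=Y^{n+1}(D_n[\bullet])$ is a groupoid for each $n<N$. If $n+1=N$, then $S_\bullet$ is the nerve of the equivalence relation of being parallel on $X(D_n)$.

Suppose $n+1<N$, and consider the map $X\to p_{n+1}^*Y^{n+1}$ of presheaves on $T$. By Lemma 4.2, $S_0\simeq X(D_n)$, and $X(D_{n+1})\to\pi_0S_1$ is surjective. This surjection respects compositions and identities, because those operations represent the inner coface and the codegeneracy of $D_n[\bullet]$. It identifies cells joined by an $(n+2)$-cell, because $\sigma=\tau\colon D_{n+1}\to D_{n+2}$ in $E_{n+1}$. As $X$ is groupoidal, every arrow of the homotopy category has a left inverse. So this category is a groupoid.

The presheaf $Y^0$ is constant, and we regard it as a space. By Lemma 4.4, the map of globular spaces $Y^N\to Y^0$ is a composite of covers. Since $X$ and $Y^N$ agree below dimension $N$, the induced map $\psi\colon\|X\|\to Y^0$ satisfies:
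$$\pi(X,s)\to\pi(Y^0,\psi s)\ \text{ is surjective for all $k$-boundaries $s$ with }k<N. \tag{2}$$

**Step 2: comparison with $RX$.** Put $X^n=(p_n)_!X$. Then $X^n\simeq q_!X^{n+1}$, and $X^0\simeq RX$ by Proposition 3.3. The map $X\to p_N^*Y^N$ induces maps $X^n\to Y^n$ for $n\le N$. We claim:

> $X^n(A)\to Y^n(A)$ is an equivalence if $\dim A<n$, and is $(N-1-n)$-connected if $\dim A=n$.

Consider first $n=N$. If $\dim A<N$, then $T(A,B)=E_N(A,B)$ for all $B$. So the unit $V(A)\to((p_N)_!V)(A)$ is an equivalence for representable $V$, and hence for all $V\in\mathcal P(T)$. Thus $X^N(A)\simeq X(A)=Y^N(A)$. The connectivity assertion is vacuous.

To pass from $n+1$ to $n$, use Lemma 4.2. The case $\dim A<n$ is immediate. If $\dim A=n$, the map $X^{n+1}(A[k])\to Y^{n+1}(A[k])$ is an equivalence for $k=0$ and is $(N-2-n)$-connected for $k\ge1$. Now (H3) proves the claim.

Thus $\psi$ factors as the inclusion $\varphi\colon\|X\|\to RX$ followed by an $(N-1)$-connected map. Given a $k$-boundary $s$, take $N=k+2$. Then $\pi(RX,\varphi s)\to\pi(Y^0,\psi s)$ is injective. By (2), $\pi(X,s)\to\pi(RX,\varphi s)$ is surjective. This proves the theorem for graded $T$.

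**Step 3: arbitrary coherators.** Let $T$ be any coherator. Choose a graded coherator $C$. One is obtained by adjoining, at each stage, fillers for all boundaries as in Corollary 3.2(2). Since $C$ is cellular and every $F_TB$ is contractible, there is a morphism of theories $u\colon C\to T$.

Consider the transformation
$$\operatorname{colim}_{C^{op}}u^*V\to\operatorname{colim}_{T^{op}}V$$
of colimit-preserving functors on $\mathcal P(T)$. For representable $V=F_TB$, its target is contractible. So is its source, by the graded case and Lemma 2.2, since $u^*F_TB$ is a contractible $C$-model. The transformation is therefore an equivalence. The theorem for $X$ now follows from the theorem for $u^*X$, which has the same underlying globular set. ∎

## 5. The homotopy hypothesis

Let $T$ be a coherator or a categorical coherator. As the spaces $\|A\|$ are contractible, $A\mapsto\|A\|$ extends to a functor $T\to\mathrm{Top}$. Fix any such extension. It defines $\Pi W(A)=\mathrm{Top}(\|A\|,W)$ and a left adjoint $|-|$ of $\Pi$, with $|FK|=\|K\|$.

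Every cell of $\Pi W$ is the image of a cell of a contractible model $\Pi\mathbb B^n$, so $\Pi W$ is groupoidal. The evaluation map $\|\Pi W\|\to W$ is a presentation by definition. By Lemma 2.2, $\Pi$ preserves and reflects weak equivalences.

**Proposition 5.1.** *If $X$ is cellular and groupoidal, then the canonical map $\|X\|\to|X|$ is a presentation, and the unit $X\to\Pi|X|$ is a weak equivalence.*

*Proof.* We first extend $\|X\|\to|X|$ to a map $RX\to|X|$ that is natural on all of $\mathrm{Mod}(T)$. We proceed over the cells in Proposition 3.3(1). By the Yoneda lemma, extending over $X(A)\times\mathbb B^m$ amounts to extending one map $S^{m-1}\to|FA|=\|A\|$ over $\mathbb B^m$. This is possible because $\|A\|$ is contractible.

Suppose $RX\to|X|$ is a weak equivalence, and $X'$ is obtained from $X$ by attaching cells $e_i$. Then
$$RX\cup\bigcup e_i\to|X|\cup\bigcup e_i=|X'|$$
is a weak equivalence, by left properness of $\mathrm{Top}$. By Proposition 3.3(2), so is $RX'\to|X'|$. Starting from $\emptyset$ and passing to unions, $RX\to|X|$ is a weak equivalence for every cellular $X$.

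The first assertion now follows from Theorem 4.1. The second follows from Lemma 2.2, with $g$ the identity of $|X|$. ∎

**Proof of Theorem A.** By Theorem 4.1 and Lemma 2.2, a morphism $f$ is a weak equivalence if and only if $Rf$ is. So weak equivalences satisfy two-out-of-three and are closed under retracts. We check the remaining conditions of the recognition theorem [Ho, Theorem 2.1.19].

*Relative $J$-cell complexes are $I$-cofibrations and weak equivalences.* A pushout $X\to X''$ of a map in $J$ is formed in two steps. First attach a cell $y$ parallel to a given cell $x$, obtaining $X'$. Then attach a cell $e\colon x\to y$. Consider
$$RX\ \subset\ RX\cup y\cup e\ \subset\ RX'\cup e\ \subset\ RX''.$$
The first inclusion attaches a ball along a hemisphere. The second is a pushout of an inclusion as in Proposition 3.3(2), and the third is such an inclusion. So all three are trivial cofibrations. Since $R$ preserves filtered colimits, the claim follows.

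*Maps with the right lifting property against $I$ are weak equivalences and lift against $J$.* They are bijective on all the sets $\pi(X,s)$, and $J$ consists of relative $I$-cell complexes.

*A weak equivalence $f\colon X\to Y$ that lifts against $J$ also lifts against $I$.* Let $s$ be a boundary in $X$ and let $y$ fill $fs$. By Lemma 2.2, there are a filler $x$ of $s$ and a cell $fx\to y$. Here we use that $\le$ is an equivalence relation in a groupoidal model. Lift this cell to a cell $x\to x'$. Then $x'$ fills $s$, and $fx'=y$.

This gives the model structure. The maps in $J$ have retractions, so all objects are fibrant and the structure is right proper.

For left properness, let $X\to Y$ be a weak equivalence. Attach cells $e_i$ to $X$ and the corresponding cells to $Y$, obtaining $X'\to Y'$. The map $RX\cup\bigcup e_i\to RY\cup\bigcup e_i$ is a weak equivalence. By Proposition 3.3(2), so is $RX'\to RY'$. Passing to unions and retracts gives the result for all cofibrations.

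Finally, $|-|$ sends $I$ to cofibrations and $J$ to trivial cofibrations. Its right adjoint reflects weak equivalences, and all spaces are fibrant. Cofibrant models are retracts of cellular ones, so the unit is a weak equivalence on them by Proposition 5.1. The adjunction is therefore a Quillen equivalence [Ho, Corollary 1.3.16]. ∎

**Proof of Theorem D(1).** The small object argument gives a natural trivial fibration $QX\to X$ with $QX$ cellular. If $X$ is groupoidal, so is $QX$, since inverses and their witnessing cells can be lifted. By Proposition 5.1, we have natural weak equivalences
$$X\leftarrow QX\to\Pi|QX|.$$
As $\Pi$ reflects weak equivalences, $|Q-|$ preserves weak equivalences between groupoidal models.

For a space $W$, the composite $Q\Pi W\to\Pi|Q\Pi W|\to\Pi W$ is the given trivial fibration. Hence the natural map $|Q\Pi W|\to W$ is a weak equivalence. So $|Q-|$ is a homotopy inverse of $\Pi$. The same argument applies when $T$ is a coherator. ∎

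## 6. Path objects, truncations and inverses

### Proof of Theorem B

We omit $F$ from the notation, and use three facts from [L1].

* The suspension $\Sigma\colon\mathrm{Mod}(T)\to\partial D_1/\mathrm{Mod}(T)$ is cocontinuous, and sends $I$ into $I$ and $J$ into $J$ (§4 there). So it preserves cofibrations and trivial cofibrations.
* $\mathrm{Cyl}(D_0)=D_1$, and $\mathrm{Cyl}(D_n)$ is the colimit of
$$D_n\amalg_{D_0}D_1\xleftarrow{\,w\,}D_n\xrightarrow{\Sigma\iota_0}\Sigma\mathrm{Cyl}(D_{n-1})\xleftarrow{\Sigma\iota_1}D_n\xrightarrow{\,w\,}D_1\amalg_{D_0}D_n,$$
where the maps $w$ are whiskerings (Definition 5.2).
* The latching maps of $(\iota_0,\iota_1)\colon D_\bullet\amalg D_\bullet\to\mathrm{Cyl}(D_\bullet)$ are cofibrations (Proposition 5.5). They are the maps
$$\mathrm{Cyl}(\partial D_n)\amalg_{\partial D_n\amalg\partial D_n}(D_n\amalg D_n)\to\mathrm{Cyl}(D_n). \tag{3}$$

By the last fact, $(\iota_0,\iota_1)$ is a levelwise cofibration, and $\mathrm{Cyl}(\sigma)$ and $\mathrm{Cyl}(\tau)$ are cofibrations.

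We show by induction that $\mathrm{Cyl}(D_n)$ is contractible. Put $B=D_n\amalg_{D_0}D_1$, and let $M$ be the pushout of the left-hand span above. By induction $\iota_0$ is a trivial cofibration, and so is $\Sigma\iota_0$. Hence $M$ is contractible.

The map $D_n\to M$ induced by $\Sigma\iota_1$ factors as
$$D_n\to B\amalg_{\partial D_1}D_n\to M.$$
The first map is a pushout of the inclusion of the two endpoints of $B$. The second is a pushout of $\Sigma(\iota_0,\iota_1)$. So $D_n\to M$ is a cofibration between contractible models, and hence is trivial. Its pushout $D_1\amalg_{D_0}D_n\to\mathrm{Cyl}(D_n)$ is then a weak equivalence, which completes the induction.

It follows that $\mathrm{Cyl}(\sigma)$ and $\mathrm{Cyl}(\tau)$ are trivial cofibrations. For a globular sum $A$, the model $\mathrm{Cyl}(A)$ is an iterated pushout of contractible models along composites of these maps. So it is contractible.

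Now suppose $\mathrm{Cyl}$ has been extended to $T_\alpha$, with $\iota_0$ and $\iota_1$ natural. Let $\rho\colon D_k\to A$ be a new generator, with source $f$ and target $g$. By naturality, the four maps $\mathrm{Cyl}(f)$, $\mathrm{Cyl}(g)$, $\iota_0\rho$ and $\iota_1\rho$ define a map from the domain of (3), for $n=k$, to $\mathrm{Cyl}(A)$. Since $\mathrm{Cyl}(A)$ is contractible, this map extends along (3). Call the extension $\mathrm{Cyl}(\rho)$.

The universal property of $T_{\alpha+1}$, applied in the category of cospans of models, extends the functor together with both transformations. Passing to the colimit gives the extension to $T$. Then $\mathbb PX=\mathrm{Hom}(\mathrm{Cyl}(-),X)$ is a model, and its two projections to $X$ are morphisms. ∎

### Proof of Theorem C

As in [HL, §2], an *$n$-groupoid* is a model in which the source and target maps $X(D_{k+1})\to X(D_k)$ are equal and bijective for all $k\ge n$.

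For a model $X$, let $t_nX$ be the globular set that agrees with $X$ below dimension $n$ and consists of the homotopy classes of $n$-cells in each dimension $\ge n$. Let $\gamma\colon X\to t_nX$ be the projection.

Every map $a\colon A\to t_nX$ from a globular sum lifts to a map $\tilde a\colon A\to X$. To construct one, choose a representative of each homotopy class of $n$-cells, and use its iterated identities in higher dimensions.

By induction on $\alpha$, define $\rho(a)=\gamma\rho(\tilde a)$ for each generator $\rho\colon D_k\to A$. This does not depend on the lift:

* If $k<n$, the lift is unique, because $\dim A\le k$.
* If $k=n$, two lifts extend to a map $A[1]\to X$. The two copies of $\rho$ in $FA[1]$ are parallel by Corollary 3.2, so they are joined by a cell.
* If $k>n$, a $k$-cell of $t_nX$ is determined by its source, which is independent of the lift by induction.

So $t_nX$ is an $n$-groupoid and $\gamma$ is a morphism. Every morphism from $X$ to an $n$-groupoid factors uniquely through $\gamma$. Thus the $n$-groupoids form a reflective subcategory, which is closed under filtered colimits.

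The map $\gamma$ is bijective on $\pi_k$ for $k\le n$, and $t_nX$ has no homotopy above degree $n$. So $\gamma$ is a weak equivalence whenever $X$ has no homotopy above degree $n$. The $n$-groupoids therefore have the same homotopy theory as the models with that property. The functors $|Q-|$ and $\Pi$ identify this with the homotopy theory of $n$-types.

To transfer the model structure, it suffices to show that relative $t_nJ$-cell complexes are weak equivalences. In $n$-groupoids, a pushout of a map in $t_nJ$ has the form $X\to X''\to t_nX''$, where $X\to X''$ is a pushout of a map in $J$. The first map is a weak equivalence by Theorem A. So $X''$ has no homotopy above degree $n$, and the second map is a weak equivalence too. Homotopy groups commute with filtered colimits, which finishes the proof. ∎

### Proof of Theorem D(2)

Let $T^{lr}$ be obtained from $T$ by freely adjoining operations that assign to each $n$-cell $u\colon x\to y$, for $n\ge1$, cells
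$$\ell(u),\,r(u)\colon y\to x,\qquad \lambda(u)\colon1_x\to\ell(u)\circ u,\qquad \mu(u)\colon1_y\to u\circ r(u).$$
Let $T^{inv}$ be the variant with a single operation $\ell=r$. Both theories are graded and cellular, since each new generator can be inserted at a finite stage of the tower. We must decide whether their free models on globular sums are contractible.

Let $Y$ be the $T$-model underlying the free $T^{lr}$-model on a globular sum $B$. By the argument for (1), $Y$ is the union of $T$-models
$$\emptyset=Y_{-1}\subset Y_0=FB\subset Y_1\subset\cdots.$$
Here $Y_{m+1}$ is obtained by attaching $\ell(u)$ and $r(u)$, and then $\lambda(u)$ and $\mu(u)$, for each positive-dimensional cell $u$ of $Y_m$ not in $Y_{m-1}$. So $Y$ is cellular and groupoidal. By Proposition 5.1 and Lemma 2.2, it is contractible if and only if $|Y|$ is. The same discussion applies to $T^{inv}$.

Attaching $\ell(u)$ and $\lambda(u)$ is a pushout of the universal such attachment $FD_n\to V_n$. We claim that $|V_n|$ is contractible. The two $n$-cells $u$ and $\ell(u)$ form a sphere $S^n$, to which $\lambda(u)$ is attached. On one hemisphere the attaching map is $1_x$, which lands in the $(n-1)$-skeleton. On the other it is
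$$\mathbb B^n\to\|D_n\amalg_{D_{n-1}}D_n\|\xrightarrow{(u,\ell(u))}S^n.$$
The first arrow is a map of $n$-balls that restricts to a homeomorphism of their boundaries. So the attaching map has cellular class $\pm u\pm\ell(u)$, and hence degree $\pm1$. This proves the claim.

The same holds for $r(u)$ and $\mu(u)$. So each $|Y_m|\to|Y_{m+1}|$ is a trivial cofibration, and $|Y|\simeq\|B\|$ is contractible. Hence $T^{lr}$ is a coherator.

For $T^{inv}$, attaching $\ell(u)$ and $\lambda(u)$ again preserves the homotopy type. The attaching map of $\mu(u)$ now factors through the contractible space $|V_n|$. So $|Y_{m+1}|$ is equivalent, under $|Y_m|$, to the wedge of $|Y_m|$ with one sphere $S^{n+1}$ for each new $n$-cell $u$. Since $FB$ has a 1-cell, $H_2(|Y|)\ne0$. Hence $T^{inv}$ is not a coherator. ∎

This dichotomy parallels the distinction between bi-invertible maps and quasi-inverses in homotopy type theory [U, Chapter 4].
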